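\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{thm}{\bf Theorem}[section]
\newtheorem{coro}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}

\begin{document}

\title[A Carleson type formula and the reciprocal problem]{A Carleson type formula in the ball and the reciprocal problem in the Drury--Arveson space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{primary 46E22; secondary 32A37, 47A16}
\keywords{Weighted Dirichlet space, Drury--Arveson space, Carleson formula, reciprocal problem}

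\begin{abstract}
We prove a Carleson type formula for zero free functions in weighted Dirichlet spaces of the unit ball, in the optimal range of weights. We then determine the spaces of this scale which contain $1/f$ whenever they contain $f$ and $\inf|f|>0$. The Drury--Arveson space $H^2_d$ has this property if and only if $d\le 6$. This settles a problem of Fang and Xia in every dimension.
\end{abstract}
\maketitle

\section{\bf Introduction and statement of the main results.}

Let $\cD$ denote the Dirichlet space of the unit disk. A classical formula of Carleson \cite{Car} computes the Dirichlet integral of an outer function from its modulus on the circle. Bouya and Hartmann \cite{BH} obtained a two sided estimate of the same nature for the spaces $\cD_\alpha$ given by the weights $(1-|z|)^\alpha$, $0\le\alpha<1$. Other descriptions of norms through moduli can be found in \cite{Ale,Boe,Dya,Shi}.

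Two properties of these spaces show how much the modulus controls. If $f$ is in the space and is bounded away from zero, then $1/f$ is in the space. If $f$ and $h$ are in the space and $|h|\le|f|$, then $h$ belongs to $[f]$, the closure of the polynomial multiples of $f$ \cite{Ale,RS}.

On the unit ball $\B$ of $\C^d$ the most studied space of this scale is the Drury--Arveson space $H^2_d$, with reproducing kernel $(1-\la z,w\ra)^{-1}$. Its norm involves derivatives of order $(d-1)/2$, and even the first property is in question. This is the \emph{reciprocal problem} of Fang and Xia \cite{FX}:
\begin{quote}
If $f\in H^2_d$ and $\inf_\B|f|>0$, does $1/f$ belong to $H^2_d$?
\end{quote}
The answer is yes for $d\le3$, where one derivative suffices. It is yes for multipliers, by the corona theorem of Costea, Sawyer and Wick \cite{CSW}. Richter and Sunkes \cite{RSu} proved it for functions which also belong to the Bloch space. To our knowledge no dimension $d\ge4$ had been decided. As for the second property, Aleman, Perfekt, Richter and Sundberg \cite{APRS} showed that if $f$ and $h$ are multipliers and $|h|\le|f|$, then a power of $h$ belongs to $[f]$.

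In this paper we solve the reciprocal problem for the whole scale of weighted Dirichlet spaces of the ball. The positive part comes from a formula for the norm in terms of the modulus.

\medskip

We now define the spaces. Let $\Sp=\partial\B$, let $\sigma$ and $V$ be the normalized Lebesgue measures on $\Sp$ and $\B$, and let $R=\sum z_j\partial/\partial z_j$. For $s>0$, the space $\cD^s$ consists of the holomorphic functions on $\B$, with homogeneous expansion $f=\sum f_k$, such that
\[
\|f\|_s^2:=\sum_{k\ge0}(k+1)^{2s}\|f_k\|^2_{L^2(\sigma)}<\infty .
\]
Up to equivalent norms, $\cD_\alpha=\cD^{(1-\alpha)/2}$ when $d=1$, and $H^2_d=\cD^{(d-1)/2}$ when $d\ge2$. We fix an integer $N>s$ and put $dV_s:=(1-|z|)^{2(N-s)-1}dV$. Then
\begin{equation}\label{norm}
\|f\|_s^2\asymp|f(0)|^2+\int_\B|R^Nf|^2\,dV_s .
\end{equation}
The constants implied by $\lesssim$ and $\asymp$ depend only on $d$, $s$ and $N$. For a smooth function $u$ we set
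\[
L(u):=\sum_{k=1}^N|R^ku|^{N/k},
\]
and, when $u$ is real,
\[
\cC_s(u):=e^{2u(0)}+\int_\B e^{2u}L(u)^2\,dV_s .
\]
Here is our first main result.

\begin{thm}\label{formula}
Let $0<s<\frac{d+5}4$. For every holomorphic function $f$ without zeros in $\B$,
\begin{equation}\label{main}
\|f\|_s^2\asymp\cC_s(\log|f|).
\end{equation}
\end{thm}

If $f$ is outer, then $\log|f|$ is the Poisson integral of its boundary values, so the right hand side is computed from the modulus on $\Sp$. Unlike the formulas of \cite{Car,BH}, it is an integral over the ball. For $N=1$ the statement is trivial. For $N\ge2$ it says that, on average, the terms in the expansion of $R^N(e^{\log f})$ do not cancel. It can be compared with Maz'ya's inequality $\int|\nabla v|^4v^{-2}\lesssim\int|\nabla^2v|^2$ for nonnegative test functions \cite{Maz}.

\begin{coro}\label{cor}
Let $0<s<\frac{d+5}4$ and let $f\in\cD^s$ satisfy $|f|\ge c>0$. Then
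\[
\|1/f\|_s\lesssim c^{-2}\|f\|_s .
\]
Moreover $\log f\in\cD^s$, and $f^\gamma\in\cD^s$ for every real $\gamma\le1$.
\end{coro}

\begin{proof}
We may assume that $c=1$, so that $u=\log|f|\ge0$. Then $\cC_s(-u)\le\cC_s(u)$, and $\cC_s(\gamma u)\le C_\gamma\,\cC_s(u)$ for $\gamma\le1$. Also $|R^N\log f|=2|R^Nu|\le2e^uL(u)$. Now apply \eqref{main} and \eqref{norm}.
\end{proof}

Our second main result shows that the restriction on $s$ is not due to the method.

\begin{thm}\label{recip}
Let $s>0$. The following assertions are equivalent.
\begin{enumerate}
\item[1.] $1/f\in\cD^s$ for every $f\in\cD^s$ with $\inf_\B|f|>0$.
\item[2.] $s<\frac{d+5}4$ or $s\ge\frac d2$.
\end{enumerate}
In particular, the reciprocal problem in $H^2_d$ has a positive answer for $d\le6$ and a negative answer for $d\ge7$.
\end{thm}

The space $H^2_7$ sits exactly at the endpoint $s=(d+5)/4$. When the property fails, we shall see that it fails for a generic function of modulus at least $1$.

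The formula also gives the second property mentioned above for zero free generators, with no power and no multiplier assumption.

\begin{thm}\label{dom}
Let $0<s<\frac{d+5}4$; this covers $H^2_d$ for $2\le d\le6$. If $f,h\in\cD^s$, $f$ has no zeros in $\B$ and $|h|\le|f|$, then $h\in[f]$.
\end{thm}

Finally, the range in Theorem \ref{formula} is optimal in every dimension. Put
\[
q(z):=d^{d/2}z_1z_2\cdots z_d .
\]
We have $|q|<1$ on $\B$ by the inequality of the means.

\begin{thm}\label{example}
If $s\ge\frac{d+5}4$, then $\cC_s(\log|1-q|)=\infty$.
\end{thm}

Let us explain the threshold. At most places and scales, a function of $\cD^s$ is close to a polynomial. A polynomial with no zeros in the ball can vanish on the sphere only on a complex tangential set. The nonisotropic $t$-neighborhood of such a set has measure at most about $t^{(d+1)/2}$, and the polynomial is $O(t)$ there. This leads to the condition $2s<2+\frac{d+1}2$.

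Some of the ingredients have a history. Lemma \ref{zeros} uses the argument of Harvey and Wells \cite{HW} on zero sets of strictly plurisubharmonic functions. The covering argument in Lemma \ref{poly} is in the spirit of Federer's dimension reduction \cite{Fed}. The counterexample adapts Dahlberg's mechanism for real Sobolev spaces \cite{Dah}. The use of $q$ to embed spaces of one variable goes back to Arveson \cite{Arv}; see also \cite{APRS}.

Section \ref{aux} collects some auxiliary estimates, and Section \ref{sets} studies polynomials without zeros. In Section \ref{suff} we prove Theorems \ref{formula} and \ref{dom} and the sufficiency of condition 2 in Theorem \ref{recip}. Its necessity is shown in Section \ref{nec}, and Theorem \ref{example} in Section \ref{ex}.

\section{\bf Auxiliary results.}\label{aux}

Integration in polar coordinates gives
\begin{equation}\label{berg}
\int_\B|f|^2dV_s\asymp\sum_{k\ge0}(k+1)^{2(s-N)}\|f_k\|^2_{L^2(\sigma)},
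\end{equation}
which contains \eqref{norm}. We write $(a)_k=a(a+1)\cdots(a+k-1)$. For a multi-index $\mathbf m$ we have $\|z^{\mathbf m}\|^2_{L^2(\sigma)}=\mathbf m!/(d)_{|\mathbf m|}$, so Stirling's formula yields
\begin{equation}\label{qn}
\|q^n\|^2_{L^2(\sigma)}\asymp(n+1)^{-(d-1)/2}.
\end{equation}
We use two facts from \cite[Section 5.1]{Rud}. The function $|1-\la z,y\ra|^{1/2}$ satisfies the triangle inequality on $\overline\B$. The set
\[
Q(\zeta,t):=\{\xi\in\Sp:|1-\la\xi,\zeta\ra|\le t\}
\]
has measure $\asymp t^d$ for $\zeta\in\Sp$ and $0<t\le1$.

Let $f$ be zero free. Then $R^k\log f=2R^k\log|f|$. Give $R^k$ the weight $k$. The quotient $R^jf/f$ is a homogeneous polynomial of weight $j$ in the functions $R^k\log f$, and conversely. Hence
\begin{equation}\label{faa}
L(\log|f|)\asymp\max_{1\le j\le N}|R^jf/f|^{N/j}.
\end{equation}
In particular $|R^Nf|\lesssim|f|L(\log|f|)$. So the inequality $\lesssim$ in \eqref{main} holds for every $s$, and only the converse has to be proved.

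\begin{lem}\label{cara}
Let $g$ be holomorphic, with $0<|g|\le M$, on the disk of center $t$ and radius $\rho$. Then
\[
|g(t)|\,\big|\rho^k(\log g)^{(k)}(t)\big|^{N/k}\lesssim M,\qquad 1\le k\le N .
\]
\end{lem}

\begin{proof}
The function $\log(M/g)$ has nonnegative real part. By Carath\'eodory's inequality, $|\rho^k(\log g)^{(k)}(t)|\le2\,k!\log(M/|g(t)|)$. It remains to note that $x\log^{N/k}(1/x)$ is bounded on $(0,1]$.
\end{proof}

For $G\ge0$ on $\Sp\times(0,1/4]$ we put
\[
I(G):=\int_0^{1/4}\int_\Sp G(\zeta,t)^2\,d\sigma(\zeta)\frac{dt}{t^{2s+1}} .
\]

\begin{lem}\label{sum}
Let $0<\theta<1$ and $0<\eta\le1/4$, and let $G$ be bounded on each set $\Sp\times[\tau,1/4]$, $\tau>0$. Suppose that
\[
\int_\Sp G(\zeta,\theta t)^2d\sigma\le\frac{\theta^{2s}}2\int_\Sp G(\zeta,t)^2d\sigma+\int_\Sp H(\zeta,t)^2d\sigma,\qquad 0<t\le\eta .
\]
Then $I(G)\le C_{\theta,\eta}\big(I(H)+\sup_{t\ge\theta\eta}G^2\big)$.
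\end{lem}

\begin{proof}
Multiply by $\theta^{-2s}t^{-2s-1}$ and integrate over $(\tau,\eta)$. This bounds the part of $I(G)$ over $(\theta\tau,\theta\eta)$ by half of the part over $(\tau,\eta)$, plus $\theta^{-2s}I(H)$. The parts of $I(G)$ involved are finite, so we can absorb and let $\tau\to0$.
\end{proof}

We next magnify the ball near a boundary point. Write $w=(w_1,w')\in\C\times\C^{d-1}$ and let
\[
\Omega:=\{w:2\re w_1>|w'|^2\}
\]
be the Siegel domain. It is exhausted, as $\theta\to0$, by the compact convex sets
\[
K_\theta:=\{w:|w_1|\le6/\theta,\ 2\re w_1-|w'|^2\ge\theta\},\qquad 0<\theta\le1 .
\]
Let $U$ be the closed Euclidean ball of center $\be:=(1,0)$ and radius $1/4$.

Given $\zeta\in\Sp$ and $0<t\le1/4$, choose unitary coordinates in which $\zeta=(1,0)$ and define
\[
A(w)=A_{\zeta,t}(w):=(1-tw_1,\sqrt t\,w').
\]
Then
\begin{equation}\label{A}
1-\la Aw,Av\ra=t\big(w_1+\bar v_1-\la w',v'\ra-tw_1\bar v_1\big).
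\end{equation}
Consider the Whitney regions and the local maxima
\[
W(\zeta,t):=\{z:|1-\la z,\zeta\ra|\le2t,\ 1-|z|^2\ge t\},\qquad S(\zeta,t):=\max_{W(\zeta,t)}|f| .
\]
By \eqref{A} and the triangle inequality,
\begin{equation}\label{incl}
U\subset A^{-1}W(\zeta,t),\qquad A^{-1}W(\xi,\theta t)\subset K_\theta\quad\text{for }\xi\in Q(\zeta,t),\ 0<\theta\le1 .
\end{equation}
Throughout the paper we write
\[
g(\tau)=g_\zeta(\tau):=f(e^{-\tau}\zeta),\qquad\re\tau>0,
\]
so that $g^{(j)}(\tau)=(-1)^jR^jf(e^{-\tau}\zeta)$. The points $e^{-\tau}\zeta$ with $|\tau-t|\le t/4$ belong to $W(\zeta,t)$.

The next lemma measures the distance from $f\circ A$ to the polynomials.

\begin{lem}\label{E}
To every $f\in\cD^s$ one can associate a function $E\ge0$ on $\Sp\times(0,1/4]$, with $I(E)\lesssim\|f\|_s^2$, such that the following holds. For every $\theta\in(0,1]$ there are $t_\theta\in(0,1/4]$ and $C_\theta$, independent of $f$, such that for $\zeta\in\Sp$ and $t\le t_\theta$:
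\begin{enumerate}
\item[(a)] the derivatives of order $2N$ of $f\circ A_{\zeta,t}$ are bounded by $C_\theta E(\zeta,t)$ on $K_\theta$;
\item[(b)] $t^N|g_\zeta^{(N)}(\tau)|\le C_\theta E(\zeta,t)$ for $\theta t\le\tau\le t$;
\item[(c)] $S(\xi,\theta t)\le C_\theta\big(S(\zeta,t)+E(\zeta,t)\big)$ for $\xi\in Q(\zeta,t)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let
\[
F(y):=\frac{(1-|y|^2)^N}{N!}\,\prod_{j=1}^N(R+d+j)f(y).
\]
By \eqref{berg}, $\int_\B|F|^2(1-|y|^2)^{-2s-1}dV\lesssim\|f\|_s^2$. Checking on monomials, we find
\begin{equation}\label{repr}
f(z)=\int_\B\frac{F(y)}{(1-\la z,y\ra)^{d+1}}\,dV(y).
\end{equation}
Define
\[
E(\zeta,t):=t^N\int_\B\frac{|F(y)|}{\Delta^{d+1+N}}\,dV(y),\qquad\Delta:=|1-(1-t)\la\zeta,y\ra| .
\]
By \cite[Theorem 2.10]{Zhu}, the integral operator with kernel
\[
(1-|z|^2)^N|1-\la z,y\ra|^{-d-1-N}
\]
with respect to $dV(y)$ is bounded on $L^2((1-|z|^2)^bdV)$ when $-2N<b+1<2$. Taking $b=-2s-1$ gives $I(E)\lesssim\|f\|_s^2$.

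Take $\zeta=(1,0)$, $t\le t_\theta:=\theta^3/72$ and $z=Aw$ with $w\in K_\theta$. By \eqref{A}, $1-|z|^2\ge\theta t/2$ and $|1-\la z,\zeta\ra|\le6t/\theta$. Since $|1-\la z,y\ra|\ge1-|z|$, the triangle inequality gives
\[
\Delta\le t+|1-\la\zeta,y\ra|\le C_\theta|1-\la z,y\ra|,\qquad y\in\B .
\]
We also have $t\le\Delta$ and $|y'|^2\le2(1-|y_1|)\le2\Delta$.

Now differentiate \eqref{repr} with respect to $w$. A derivative in $w_1$ contributes a factor at most $C_\theta t/\Delta$. A derivative in $w'$ contributes a factor at most $C_\theta\sqrt t\,|y'|/\Delta$. Both are at most $C_\theta(t/\Delta)^{1/2}$, which proves (a).

For (b), note that $e^{-\tau}\zeta\in AK_\theta$ and that $R^N$ applied to the kernel in \eqref{repr} is $O(|1-\la z,y\ra|^{-d-1-N})$.

For (c), the derivatives of $f\circ A$ at $\be$ of order less than $2N$ are $O(S(\zeta,t))$, by \eqref{incl} and Cauchy's estimates. Apply Taylor's formula on $K_\theta$, together with (a) and \eqref{incl}.
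\end{proof}

\section{\bf The sets $\cO(P,\theta)$.}\label{sets}

Let $\cP$ be the set of polynomials of degree less than $2N$ which have no zeros in $\Omega$. We put
\[
\varrho(w,v):=|w_1+\bar v_1-\la w',v'\ra|,\qquad B(x,r):=\{w\in\overline\Omega:\varrho(w,x)\le r\},
\]
for $x\in\partial\Omega$ and $r>0$. The affine map
\[
T_{x,r}(w):=\big(x_1+rw_1+\sqrt r\la w',x'\ra,\ x'+\sqrt r\,w'\big)
\]
is an automorphism of $\Omega$. It sends $0$ to $x$ and multiplies $\varrho$ by $r$. Hence it maps $B(0,1)$ onto $B(x,r)$, and $P\circ T_{x,r}\in\cP$ for $P\in\cP$.

Let $X:=\partial\Omega\cap B(0,1)$. For $x\in X$ and $r\le2$, the set $B(x,r)$ is compact, has Euclidean diameter $O(\sqrt r)$, and lies in a fixed closed Euclidean ball $K_*$. We use the norm $\|P\|:=\max_{B(0,1)}|P|$. By Hurwitz's theorem, $\{P\in\cP:\|P\|=1\}$ is compact.

Choose $C_1$ such that $\max_{K_*}(|P|+|\nabla P|)\le C_1\max_U|P|$ for all polynomials of degree less than $2N$. We fix once and for all $\delta>0$ with
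\begin{equation}\label{delta}
C_1\delta\le\frac12,\qquad\delta\sum_{j=1}^N4^jj!\le\frac14 .
\end{equation}
We say that a function $\phi$ \emph{oscillates} on a set $K$ if there are $w,\tilde w\in K$ such that
\[
|\phi(w)-\phi(\tilde w)|\ge\delta|\phi(w)| .
\]
For $P\in\cP$ and $0<\theta\le1$ we define
\[
\cO(P,\theta):=\{x\in X:P\text{ oscillates on }B(x,2\theta)\}.
\]
To estimate this set we first look at the boundary zeros of $P$.

\begin{lem}\label{zeros}
Let $P\in\cP$ and $D>\frac{d-1}2$. The set $\{x\in X:P(x)=0\}$ can be covered by finitely many sets $\{x\in\partial\Omega:\varrho(x,x_i)<r_i\}$, with $x_i\in\partial\Omega$, $r_i\le1/2$ and $\sum r_i^D\le1$.
\end{lem}

\begin{proof}
For $d=1$ the set is finite, so let $d\ge2$. If $x\in\partial\Omega$, the polynomial $\lambda\mapsto P(x_1+\lambda,x')$ has no zeros for $\re\lambda>0$, so it is not identically zero. For $k\ge1$, let $Z_k$ be the set of $x\in\partial\Omega$ for which it vanishes to order exactly $k$ at $0$.

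Fix $x\in Z_k$. By the implicit function theorem, the zeros of $\partial_1^{k-1}P$ near $x$ form a holomorphic graph $\{(\chi(y),y)\}$. For $y$ near $x'$, the polynomial $P(\cdot,y)$ has degree at least $k$, and its zeros lie in the half plane $2\re w_1\le|y|^2$. By the Gauss--Lucas theorem, so do the zeros of $\partial_1^{k-1}P(\cdot,y)$. Therefore
\[
\omega(y):=|y|^2-2\re\chi(y)\ge0 .
\]
The points of $Z_k$ near $x$ lie on the graph and satisfy $\omega(y)=0$. At such a point $\nabla\omega(y)=0$, that is, $\bar y_j=\partial_j\chi(y)$ for all $j$. If $\tilde y$ is another zero of $\omega$, we obtain
\begin{align}
\varrho\big((\chi(\tilde y),\tilde y),(\chi(y),y)\big)
&=\Big|\chi(\tilde y)-\chi(y)-\sum_j\partial_j\chi(y)(\tilde y_j-y_j)\Big|\nonumber\\
&=O(|\tilde y-y|^2).\label{horiz}
\end{align}

The real Hessian $H$ of $\omega$ at $x'$ satisfies $H(\xi,\xi)+H(i\xi,i\xi)=4|\xi|^2$. Its kernel thus contains no complex line, and so has real dimension at most $d-1$. Hence $d-1$ of the real partial derivatives of $\omega$ have independent differentials at $x'$. It follows that the zeros of $\omega$ near $x'$ lie in a smooth submanifold of $\C^{d-1}$ of real dimension $d-1$.

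By \eqref{horiz}, a neighborhood of $x$ in $Z_k$ can therefore be covered, for every small $r$, by $O(r^{-(d-1)/2})$ sets $\{\varrho(\cdot,x_i)<r\}$. The corresponding sum of the $r^D$ tends to $0$ with $r$. Countably many such neighborhoods cover $\bigcup_kZ_k$. We cover the $j$-th one with a sum at most $2^{-j}$, and extract a finite subcover of the compact set $\{x\in X:P(x)=0\}$.
\end{proof}

The following estimates are uniform in $P$, which is the essential point. A set is called $\theta$-separated if $\varrho(x,\tilde x)\ge\theta$ for any two of its distinct points.

\begin{lem}\label{poly}
Let $D>\frac{d-1}2$. There are $C_2$ and $\theta_1\in(0,1)$, depending only on $d$, $N$ and $D$, such that for all $P\in\cP$ and $0<\theta\le1$:
\begin{enumerate}
\item[(i)] if $\theta\le\theta_1$ and $|P-P(\be)|\le\delta|P(\be)|$ on $U$, then $\cO(P,\theta)=\emptyset$;
\item[(ii)] if $x\in\cO(P,\theta)$, then $|P|\le C_2\theta\|P\|$ on $B(x,2\theta)$;
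\item[(iii)] a $\theta$-separated subset of $\cO(P,\theta)$ has at most $C_2\theta^{-D}$ points.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{delta} we have $|\nabla P|\le\frac12|P(\be)|\le|P|$ on $K_*$. So $P$ cannot oscillate on a subset of $K_*$ of diameter less than $\delta$.

(ii) There is $c>0$ such that $\|\partial_1\tilde P\|\ge c\|\tilde P\|$ for every $\tilde P\in\cP$ which oscillates on $B(0,2)$. Otherwise compactness would produce $\tilde P\in\cP$ which oscillates on $B(0,2)$ and does not depend on $w_1$. This is a polynomial in $w'$ with no zeros in $\C^{d-1}$, hence a nonzero constant, and such a constant does not oscillate.

Apply this to $\tilde P=P\circ T_{x,\theta}$. Since $\partial_1\tilde P=\theta(\partial_1P)\circ T_{x,\theta}$, we get $\|\tilde P\|\le C\theta\|P\|$. This gives (ii), because all norms on polynomials of bounded degree are equivalent.

(iii) Let $n(\theta)$ be the supremum, over $P\in\cP$, of the cardinalities in question. It is bounded on each interval $[\theta_0,1]$ with $\theta_0>0$, since $\varrho(x,\tilde x)=O(|x-\tilde x|)$ on the compact set $X$.

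Fix $P_0\in\cP$ with $\|P_0\|=1$ and take the cover given by Lemma \ref{zeros}. On the uncovered part of $X$, which is compact, $|P_0|$ is bounded below. Hence there are a neighborhood of $P_0$ and a positive $\theta_0\le\min(1,\min_ir_i)$ such that
\[
\cO(P,\theta)\subset\bigcup_iB(x_i,r_i)
\]
for all $P\in\cP$ in this neighborhood and all $\theta\le\theta_0$. The map $T_{x_i,r_i}^{-1}$ sends a $\theta$-separated subset of $\cO(P,\theta)\cap B(x_i,r_i)$ to a $(\theta/r_i)$-separated subset of $\cO(P\circ T_{x_i,r_i},\theta/r_i)$. So a $\theta$-separated subset of $\cO(P,\theta)$ has at most $\sum_in(\theta/r_i)$ points.

Finitely many of these neighborhoods cover $\{P\in\cP:\|P\|=1\}$. Let $\theta_0$ now be the least of the associated numbers. We obtain
\[
n(\theta)\le\max\sum_in(\theta/r_i),\qquad\theta\le\theta_0,
\]
where the maximum is over finitely many families $(r_i)$ with $\theta_0\le r_i\le1/2$ and $\sum r_i^D\le1$.

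Choose $C$ such that $n(\theta)\le C\theta^{-D}$ on $[\theta_0,1]$. Suppose this bound holds on $[\vartheta,1]$ for some $\vartheta\le\theta_0$. For $\vartheta/2\le\theta<\vartheta$ we have $\theta/r_i\in[\vartheta,1]$, and so
\[
n(\theta)\le C\theta^{-D}\max\sum_ir_i^D\le C\theta^{-D}.
\]
By induction the bound holds on $(0,1]$.
\end{proof}

\section{\bf The sufficiency.}\label{suff}

Except in \S\ref{bloch}, we assume in this section that $s<\frac{d+5}4$ and that $f\in\cD^s$ has no zeros. The assumption on $s$ allows us to fix $D$ with
\begin{equation}\label{D}
\frac{d-1}2<D<2+d-2s .
\end{equation}
We introduce the closed set
\[
\K:=\{(\zeta,t)\in\Sp\times(0,1/4]:f\text{ oscillates on }W(\zeta,t)\}
\]
and the function $\Psi:=S\,\mathbf 1_\K$.

\subsection{The integration on the region $\K$}

We first transfer Lemma \ref{poly} to $f$, at the places where $E$ is small compared with $S$.

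\begin{lem}\label{transfer}
There is $C_3=C_3(d,N,D)$ with the following property. For every $\theta\in(0,\theta_1]$ there is $\eta\in(0,t_\theta]$, independent of $f$, such that if $t\le\eta$ and $E(\zeta,t)\le\eta S(\zeta,t)$, then the set
\[
Y:=\{\xi\in Q(\zeta,t):(\xi,\theta t)\in\K\}
\]
satisfies:
\begin{enumerate}
\item[(i)] $Y=\emptyset$ if $(\zeta,t)\notin\K$;
\item[(ii)] $S(\xi,\theta t)\le C_3\theta S(\zeta,t)$ for $\xi\in Y$;
\item[(iii)] $\sigma(Y)\le C_3\theta^{d-D}t^d$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (i), (ii) with the constant $2C_1C_2$, and the following assertion.
\begin{enumerate}
\item[(iii$'$)] If $\xi^1,\dots,\xi^M\in Y$ and $|1-\la\xi^i,\xi^j\ra|\ge\theta t$ for $i\ne j$, then $M\le C_2\theta^{-D}$.
\end{enumerate}
This implies (iii), since for a maximal such family the sets $Q(\xi^i,\theta t)$ cover $Y$.

Fix $\theta$ and suppose that no $\eta$ works. Then one of the three assertions fails along a sequence $(f_n,\zeta_n,t_n)$ such that, with obvious notation,
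\[
t_n\to0,\qquad S_n(\zeta_n,t_n)=1,\qquad E_n(\zeta_n,t_n)\to0 .
\]
Put $A_n=A_{\zeta_n,t_n}$. The functions $f_n\circ A_n$ are bounded by $1$ on $U$. By Lemma \ref{E}(a), their derivatives of order $2N$ tend to $0$ locally uniformly in $\Omega$. So a subsequence converges locally uniformly in $\Omega$ to a polynomial $P$ of degree less than $2N$, and $\|P\|\le C_1$. By \eqref{incl}, $\max_{K_1}|P|\ge1$. Thus $P\not\equiv0$, and $P\in\cP$ by Hurwitz's theorem.

Let $\xi_n\in Y_n$. By \eqref{A}, a subsequence of $A_n^{-1}\xi_n$ converges to a point $x\in X$. If $z_n\in W(\xi_n,\theta t_n)$, then the points $A_n^{-1}z_n$ stay in the compact set $K_\theta\subset\Omega$, and by \eqref{A} their limit points belong to $B(x,2\theta)$. We apply this to two points at which $f_n$ oscillates on $W(\xi_n,\theta t_n)$, and to a point at which $|f_n|$ attains its maximum there. This gives
\[
x\in\cO(P,\theta),\qquad\limsup_nS_n(\xi_n,\theta t_n)\le\max_{B(x,2\theta)}|P|\le C_1C_2\theta,
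\]
where we used Lemma \ref{poly}(ii). So (ii) cannot fail along the sequence.

If (i) fails, then $(\zeta_n,t_n)\notin\K_n$ gives $|P-P(\be)|\le\delta|P(\be)|$ on $U$, while $\cO(P,\theta)\neq\emptyset$. This contradicts Lemma \ref{poly}(i).

If (iii$'$) fails, take $\lfloor C_2\theta^{-D}\rfloor+1$ separated points in each $Y_n$. By \eqref{A}, their limits along a subsequence form a $\theta$-separated subset of $\cO(P,\theta)$ of the same cardinality. This contradicts Lemma \ref{poly}(iii).
\end{proof}

\begin{lem}\label{hardy}
We have $I(\Psi)\lesssim\|f\|_s^2$.
\end{lem}

\begin{proof}
Let $\theta\le\theta_1$, let $\eta$ be given by Lemma \ref{transfer}, and let $t\le\eta$. We claim that
\[
\frac1{\sigma(Q(\zeta,t))}\int_{Q(\zeta,t)}\Psi(\xi,\theta t)^2d\sigma(\xi)\le C\theta^{2+d-D}\Psi(\zeta,t)^2+C_\theta E(\zeta,t)^2,
\]
with $C$ independent of $\theta$. If $E(\zeta,t)\le\eta S(\zeta,t)$, the first term on the right suffices by Lemma \ref{transfer}. Otherwise the second term suffices by Lemma \ref{E}(c).

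We integrate in $\zeta$. Since $\sigma(Q(\zeta,t))$ does not depend on $\zeta$, Fubini's theorem gives
\[
\int_\Sp\Psi(\xi,\theta t)^2d\sigma\le C\theta^{2+d-D}\int_\Sp\Psi(\zeta,t)^2d\sigma+C_\theta\int_\Sp E(\zeta,t)^2d\sigma .
\]
By \eqref{D} we can fix $\theta$ so small that $C\theta^{2+d-D}\le\theta^{2s}/2$. For $t\ge\theta\eta$ we have $\Psi\lesssim\|f\|_s$. Lemmas \ref{sum} and \ref{E} finish the proof.
\end{proof}

\subsection{The integration along the rays}

We now prove Theorem \ref{formula}. With $g=g_\zeta$, put
\[
\lambda(t):=\max_{1\le j\le N}\Big|\frac{t^jg^{(j)}(t)}{g(t)}\Big|^{1/j},\qquad\Gamma(\zeta,t):=|g(t)|\lambda(t)^N .
\]
By \eqref{faa}, $\Gamma(\zeta,t)$ is comparable to the value of $t^N|f|L(\log|f|)$ at $e^{-t}\zeta$. Lemma \ref{cara} gives $\Gamma\lesssim S$. Applied on disks of radius $1/8$, it also gives $|f|L(\log|f|)\lesssim\|f\|_s$ for $|z|\le e^{-1/4}$. It is therefore enough to show that $I(\Gamma)\lesssim\|f\|_s^2$.

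We claim that for $0<\theta<1$ and $t\le t_\theta$,
\begin{equation}\label{ray}
\Gamma(\zeta,\theta t)\le C\theta^N\Gamma(\zeta,t)+C_\theta\big(E(\zeta,t)+\Psi(\zeta,t)\big),
\end{equation}
with $C$ independent of $\theta$. Below, $S$ and $E$ are evaluated at $(\zeta,t)$. Let $\varepsilon\in(0,1/2]$ be a small number depending on $\theta$.

Suppose first that $(\zeta,t)\in\K$ or that $E>\varepsilon S$. Then \eqref{ray} follows from $\Gamma(\zeta,\theta t)\lesssim S(\zeta,\theta t)$ and Lemma \ref{E}(c).

Suppose now that $(\zeta,t)\notin\K$ and $E\le\varepsilon S$. Then $|g(\tau)-g(t)|\le\delta|g(t)|$ for $|\tau-t|\le t/4$, and $S\le2|g(t)|$. Cauchy's estimates and \eqref{delta} give
\[
\sum_{j=1}^N|t^jg^{(j)}(t)|\le\tfrac14|g(t)|,\qquad\lambda(t)\le1 .
\]
By Taylor's formula and Lemma \ref{E}(b), for $0\le j\le N$,
\begin{equation}\label{taylor}
\Big|t^jg^{(j)}(\theta t)-\sum_{i=j}^{N-1}\frac{(\theta-1)^{i-j}}{(i-j)!}\,t^ig^{(i)}(t)\Big|\le C_\theta E .
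\end{equation}
The case $j=0$ shows that $|g(\theta t)|\ge\frac12|g(t)|$ if $\varepsilon$ is small enough. For $j\ge1$ we get $|t^jg^{(j)}(\theta t)|\le N|g(t)|\lambda(t)^j+C_\theta E$. Since $N/j\ge1$ and $E\le|g(t)|$,
\begin{align*}
|g(\theta t)|^{1-N/j}\big|(\theta t)^jg^{(j)}(\theta t)\big|^{N/j}
&\le C\theta^N|g(t)|\Big(\lambda(t)^j+\frac{C_\theta E}{|g(t)|}\Big)^{N/j}\\
&\le C\theta^N\Gamma(\zeta,t)+C_\theta E .
\end{align*}
Taking the maximum over $j$ proves \eqref{ray}.

As $N>s$, we can fix $\theta$ with $2C^2\theta^{2N}\le\theta^{2s}/2$. We square \eqref{ray} and integrate in $\zeta$. Lemmas \ref{sum}, \ref{E} and \ref{hardy} then give $I(\Gamma)\lesssim\|f\|_s^2$. This proves Theorem \ref{formula}, and with it Corollary \ref{cor}. \qed

\subsection{The case $s\ge d/2$}\label{bloch}

In this range $\cD^s$ is contained in the Bloch space, and the result is of the type proved in \cite{RSu}. We include a short proof.

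Let $f\in\cD^s$ with $|f|\ge1$. We have $\max_\Sp|f_k|\lesssim(k+1)^{(d-1)/2}\|f_k\|_{L^2(\sigma)}$. The Cauchy--Schwarz inequality then gives $|t^jg^{(j)}(t)|\lesssim\|f\|_s$ for $1\le j\le N$ and $t\le1/4$. Put
\[
\Gamma^*(\zeta,t):=\max_{1\le j\le N}|t^jg^{(j)}(t)|^{N/j}.
\]
The estimate \eqref{taylor} holds for every $f\in\cD^s$, and by the bound just obtained we may replace $E$ in it by $\min(E,\|f\|_s)$. For $i\ge j$ we also have $|t^ig^{(i)}(t)|^{N/j}\le C_f\Gamma^*(\zeta,t)$. Hence
\[
\Gamma^*(\zeta,\theta t)\le C_f\theta^N\Gamma^*(\zeta,t)+C_{f,\theta}E(\zeta,t),\qquad t\le t_\theta .
\]
Lemma \ref{sum} gives $I(\Gamma^*)<\infty$. Since $|f|\ge1$, the chain rule gives $t^N|(1/g)^{(N)}(t)|\lesssim\Gamma^*(\zeta,t)$. Thus $1/f\in\cD^s$. Together with Corollary \ref{cor}, this proves the sufficiency in Theorem \ref{recip}. \qed

\subsection{Invariant subspaces}

We prove Theorem \ref{dom}. We are free to take $N\ge s+1/2$. Let $\phi:=h/f$, so that $|\phi|\le1$.

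The function $f(2+\phi)=2f+h$ belongs to $\cD^s$, has no zeros, and has modulus at least $|f|$. As in \eqref{faa},
\[
L(\phi)\lesssim L(\log|2+\phi|)\lesssim L(\log|2f+h|)+L(\log|f|).
\]
Theorem \ref{formula}, applied to $f$ and to $2f+h$, therefore gives
\begin{equation}\label{phi}
\int_\B|f|^2L(\phi)^2dV_s<\infty .
\end{equation}

Let $\phi_\varepsilon(z):=\phi(e^{-\varepsilon}z)$ for $0<\varepsilon\le1/8$. This function is holomorphic near $\overline\B$, so $\phi_\varepsilon f\in[f]$. Moreover $\phi_\varepsilon f\to h$ pointwise. Since $[f]$ is weakly closed, it suffices to show that $\|\phi_\varepsilon f\|_s$ is bounded.

By Leibniz's rule, \eqref{faa} and Young's inequality,
\[
|R^N(\phi_\varepsilon f)|\lesssim|f|\big(L(\log|f|)+L(\phi_\varepsilon)\big).
\]
So we have to bound $\int|f|^2L(\phi_\varepsilon)^2dV_s$, and only the region $|z|\ge e^{-1/8}$ matters.

Put $\ell(t):=L(\phi)(e^{-t}\zeta)$. Cauchy's estimates give $\ell(t)\lesssim t^{-N}$. Let $t\le1/8$ and $t':=t+\varepsilon$. We have $S(\zeta,t')\le2|g(t')|+\Psi(\zeta,t')$, so Taylor's formula at $t'$ gives
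\[
|g(t)|\lesssim|g(t')|+\Psi(\zeta,t')+\int_t^{t'}\tau^{N-1}|g^{(N)}(\tau)|\,d\tau .
\]
With $a:=N-s-\frac12\ge0$, it follows that
\[
|g(t)|\ell(t')t^a\lesssim|g(t')|\ell(t')(t')^a+\frac{\Psi(\zeta,t')}{(t')^{s+1/2}}+t^a\int_t^{1/4}|g^{(N)}(\tau)|\frac{d\tau}\tau .
\]
Each of the three terms is bounded in $L^2(\Sp\times(0,1/8),d\sigma\,dt)$, uniformly in $\varepsilon$. For the first this is \eqref{phi}. For the second it is Lemma \ref{hardy}. For the third it follows from Hardy's inequality and \eqref{norm}. \qed

\section{\bf The necessity.}\label{nec}

In this section $\frac{d+5}4\le s<\frac d2$. In particular $d\ge6$. We put
\[
\nu:=d-2s>0,\qquad\beta:=2s-\frac{d-1}2\ge3 .
\]
For a function $\kappa(x)=\sum\kappa_nx^n$ of one variable let $[\kappa]^2:=\sum(n+1)^\beta|\kappa_n|^2$. By \eqref{qn},
\begin{equation}\label{embed}
\|\kappa\circ q\|_s\asymp[\kappa].
\end{equation}
We begin in one variable.

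\begin{lem}\label{one}
There is a sequence of pairs $(\mu,\kappa)$, where $0<\mu<1$ and $\kappa$ is a polynomial with $\kappa(0)=1$, such that
\[
|\kappa(x)|\ge\max(\mu,1-|x|)\quad(|x|<1),\qquad[\kappa]\lesssim1,\qquad\gamma:=\mu^2[1/\kappa]\to\infty .
\]
\end{lem}

\begin{proof}
We take $\kappa=1-(1-\mu)b$, where $b$ is a polynomial with nonnegative coefficients, $b(0)=0$ and $b(1)=1$. Then $|b(x)|\le|x|$, which gives the lower bound.

If $\beta>3$, let $b(x)=x$. Then $[1/\kappa]^2\asymp\mu^{-\beta-1}$, and $\gamma\to\infty$ as $\mu\to0$.

If $\beta=3$, let
\[
b(x)=c_M\sum_{n=1}^M\frac{x^n}{n^2\log(n+1)},
\]
where $c_M\asymp1$ is chosen so that $b(1)=1$. Then $[b]\lesssim1$, while $p:=b'(1)\to\infty$ as $M\to\infty$. Fix $M$ and let $x=1-\mu/p$. By convexity $b(x)\ge1-\mu$, so $0<\kappa(x)\le2\mu$. For small $\mu$ we also have $|\kappa'(x)|\ge p/2$. Since $\kappa''(x)\le0$,
\[
(1/\kappa)''(x)\ge\frac{2\kappa'(x)^2}{\kappa(x)^3}\ge\frac{p^2}{16\mu^3}.
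\]
On the other hand, the Cauchy--Schwarz inequality gives $(1-x)|(1/\kappa)''(x)|\lesssim[1/\kappa]$. Hence $\gamma\gtrsim p$.
\end{proof}

We now concentrate $\kappa\circ q$ near a point of the sphere, and multiply it by a factor which lifts its modulus above $1$.

\begin{lem}\label{seq}
There are $h_n\in\cD^s$ such that $|h_n|\ge1$ on $\B$, $\|h_n-1\|_s\to0$ and $\|1/h_n\|_s\to\infty$.
\end{lem}

\begin{proof}
We use the equivalent norm $\|\cdot\|_*$ whose reproducing kernel is $(1-\la z,w\ra)^{-\nu}$. The monomials are orthogonal, and $\|z^{\mathbf m}\|_*^2=\mathbf m!/(\nu)_{|\mathbf m|}$.

For $0<a<1$ let $\varphi$ be the involutive automorphism of $\B$ which exchanges $0$ and $(a,0)$. Put
\[
\ell(z):=1-az_1,\qquad\varepsilon:=(1-a^2)^{\nu/2}.
\]
We have $1-\la\varphi(z),\varphi(w)\ra=(1-a^2)(1-\la z,w\ra)/(\ell(z)\overline{\ell(w)})$, see \cite[Theorem 2.2.2]{Rud}. Consequently, for every holomorphic $H$,
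\begin{equation}\label{unit}
\|H\circ\varphi\|_*=\varepsilon\|\ell^{-\nu}H\|_*,\qquad\psi:=\ell\circ\varphi=\frac{1-a^2}{1-az_1}.
\end{equation}
Fix an integer $m>\nu/2$ and put $c:=2d^{d/2}$. Let $\mu,\kappa,\gamma$ be as in Lemma \ref{one}, with $\gamma>1$. Choose $a$ so that $\varepsilon=\mu\gamma^{-1/2}$, and define
\[
\Lambda:=2c\mu^{-1/m},\qquad H:=(1+\Lambda\ell)^m\,\kappa\circ q,\qquad h:=H\circ\varphi .
\]
Note that $\varepsilon\Lambda^m\asymp\gamma^{-1/2}$.

\smallskip
\emph{The modulus of $h$.} On $\B$ we have
\[
|q|\le d^{d/2}|z'|^2\le c(1-|z_1|)\le c\re\ell,
\]
so $|1+\Lambda\ell|\ge1+2\mu^{-1/m}|q|$. If $|q|\le1/2$, then $|H|\ge(1+2|q|)(1-|q|)\ge1$. If $|q|\ge1/2$, then $|H|\ge\mu^{-1}\mu=1$. Thus $|h|\ge1$.

\smallskip
\emph{The norm of $1/h$.} The monomials $z_1^iq^n$, $i,n\ge0$, are pairwise orthogonal. The function $\ell^{-\nu}(1+\Lambda\ell)^{-m}$ depends only on $z_1$. Keeping only its constant term, we deduce from \eqref{unit} and \eqref{embed} that
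\[
\|1/h\|_*\ge\varepsilon(1+\Lambda)^{-m}\|(1/\kappa)\circ q\|_*\gtrsim\varepsilon\mu[1/\kappa]=\gamma^{1/2}.
\]

\smallskip
\emph{The norm of $h-1$.} By \eqref{unit},
\begin{equation}\label{split}
\|h-1\|_*\le\|(1+\Lambda\psi)^m-1\|_*+\varepsilon\big\|\ell^{-\nu}(1+\Lambda\ell)^m\,(\kappa-1)\circ q\big\|_* .
\end{equation}
For $1\le j\le m$ we have $\nu j/m\le\nu$ and $\nu j/m<2j$. Hence
\begin{align*}
\|\psi^j\|_*^2&\asymp(1-a^2)^{2j}\sum_{i\ge0}(i+1)^{2j-1-\nu}a^{2i}\\
&\le(1-a^2)^{2j}\sum_{i\ge0}(i+1)^{2j-1-\nu j/m}a^{2i}\lesssim\varepsilon^{2j/m}.
\end{align*}
So the first term in \eqref{split} is $\lesssim\sum_{j=1}^m(\varepsilon\Lambda^m)^{j/m}$, which tends to $0$.

For the second term, let $n\ge1$. Since $\nu\le d$,
\[
\frac{\|z_1^iq^n\|_*^2}{\|q^n\|_*^2}=\prod_{l=0}^{i-1}\frac{n+1+l}{\nu+dn+l}\le\prod_{l=0}^{i-1}\frac{2+l}{\nu+d+l}\lesssim(i+1)^{2-\nu-d}.
\]
The coefficient of $z_1^i$ in $\ell^{-\nu}(1+\Lambda\ell)^m$ is $O(\Lambda^m(i+1)^{\nu-1})$, and $\kappa-1$ has no constant term. By orthogonality, the square of the second term is
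\[
\lesssim(\varepsilon\Lambda^m)^2[\kappa]^2\sum_{i\ge0}(i+1)^{\nu-d}\lesssim\gamma^{-1},
\]
because $d-\nu=2s>1$. Letting $\gamma\to\infty$ proves the lemma.
\end{proof}

We can now finish the proof of Theorem \ref{recip}. The set
\[
\cF:=\{f\in\cD^s:|f|\ge1\text{ on }\B\}
\]
is closed in $\cD^s$. By Fatou's lemma, so are the sets $\cF_k:=\{f\in\cF:\|1/f\|_s\le k\}$.

Suppose that some $\cF_k$ has an interior point relative to $\cF$. The dilates of that point belong to $\cF$ and converge to it. So there is an interior point $f_0$ which is holomorphic near $\overline\B$. Multiplication by $f_0$ is bounded on $\cD^s$, by \eqref{norm}, \eqref{berg} and Leibniz's rule. With $h_n$ as in Lemma \ref{seq}, the functions $f_0h_n$ belong to $\cF$ and converge to $f_0$. They thus belong to $\cF_k$ for large $n$. Then $1/h_n=f_0\cdot(f_0h_n)^{-1}$ is bounded in $\cD^s$, which is a contradiction.

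Hence every $\cF_k$ is nowhere dense in the complete metric space $\cF$. By Baire's theorem, $1/f\notin\cD^s$ for all $f$ in a residual, and therefore nonempty, subset of $\cF$.

For $H^2_d$ with $d\ge2$ we have $s=\frac{d-1}2<\frac d2$, and $\frac{d-1}2<\frac{d+5}4$ if and only if $d\le6$. For $d=1$ the space is the Hardy space, where the assertion is obvious. \qed

\section{\bf The example.}\label{ex}

It remains to prove Theorem \ref{example}. Let $s\ge\frac{d+5}4$, so that $N\ge2$, and let $f=1-q$. Since $Rf=-dq$, the term $k=1$ in $L$ gives
\[
|f|\,L(\log|f|)\gtrsim|f|\,|Rf/f|^N\gtrsim\big|q^N(1-q)^{1-N}\big| .
\]
For $n\ge N$, the coefficient of $x^n$ in $x^N(1-x)^{1-N}$ is comparable to $n^{N-2}$. By \eqref{berg} and \eqref{qn},
\[
\cC_s(\log|f|)\gtrsim\sum_{n\ge N}n^{2(N-2)}\,n^{2(s-N)}\,n^{-(d-1)/2}=\sum_{n\ge N}n^{2s-(d+7)/2}.
\]
This series diverges precisely when $s\ge\frac{d+5}4$. Since the zero free polynomial $f$ belongs to every $\cD^s$, formula \eqref{main} fails for all these $s$. \qed

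\begin{thebibliography}{99}

\bibitem{Ale} A. Aleman, \emph{Hilbert spaces of analytic functions between the Hardy and the Dirichlet space}, Proc. Amer. Math. Soc. 115 (1992).

\bibitem{APRS} A. Aleman, K.-M. Perfekt, S. Richter and C. Sundberg, \emph{Cyclicity in the Drury--Arveson space and other weighted Besov spaces}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem{Arv} W. Arveson, \emph{Subalgebras of $C^*$-algebras III: Multivariable operator theory}, Acta Math. 181 (1998).

\bibitem{Boe} B. B\o e, \emph{A norm on the holomorphic Besov space}, Proc. Amer. Math. Soc. 131 (2003).

\bibitem{BH} B. Bouya and A. Hartmann, \emph{Carleson's formula for some weighted Dirichlet spaces}, arXiv preprint, January 2023.

\bibitem{Car} L. Carleson, \emph{A representation formula for the Dirichlet integral}, Math. Z. 73 (1960).

\bibitem{CSW} \c S. Costea, E. T. Sawyer and B. D. Wick, \emph{The corona theorem for the Drury--Arveson Hardy space and other holomorphic Besov--Sobolev spaces on the unit ball in $\C^n$}, Anal. PDE 4 (2011).

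\bibitem{Dah} B. E. J. Dahlberg, \emph{A note on Sobolev spaces}, Proc. Sympos. Pure Math. 35, Part 1, Amer. Math. Soc., 1979.

\bibitem{Dya} K. M. Dyakonov, \emph{Besov spaces and outer functions}, Michigan Math. J. 45 (1998).

\bibitem{FX} Q. Fang and J. Xia, \emph{Analytical aspects of the Drury--Arveson space}, in: Handbook of Analytic Operator Theory, CRC Press, 2019.

\bibitem{Fed} H. Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. 76 (1970).

\bibitem{HW} F. R. Harvey and R. O. Wells, Jr., \emph{Zero sets of non-negative strictly plurisubharmonic functions}, Math. Ann. 201 (1973).

\bibitem{Maz} V. Maz'ya, \emph{Sobolev Spaces}, second edition, Springer, 2011.

\bibitem{RS} S. Richter and C. Sundberg, \emph{A formula for the local Dirichlet integral}, Michigan Math. J. 38 (1991).

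\bibitem{RSu} S. Richter and J. Sunkes, \emph{Hankel operators, invariant subspaces, and cyclic vectors in the Drury--Arveson space}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem{Rud} W. Rudin, \emph{Function Theory in the Unit Ball of $\C^n$}, Springer, 1980.

\bibitem{Shi} N. A. Shirokov, \emph{Analytic Functions Smooth up to the Boundary}, Lecture Notes in Math. 1312, Springer, 1988.

\bibitem{Zhu} K. Zhu, \emph{Spaces of Holomorphic Functions in the Unit Ball}, Graduate Texts in Math. 226, Springer, 2005.

\end{thebibliography}

\end{document}
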